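\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{hyperref,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{theorem}

\newcommand{\AAA}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
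\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\frakY}{\mathfrak{Y}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\Dhat}{\widehat{\mathcal{D}}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SSupp}{SS}
\DeclareMathOperator{\Sw}{Sw}

\begin{document}
\title{\'Etale and crystalline companions have the same characteristic cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth scheme over a finite field of characteristic $p$. Kedlaya proved that algebraic lisse $\ell$-adic sheaves on $X$ have companions among overconvergent $F$-isocrystals. We prove a microlocal strengthening: the Beilinson--Saito characteristic cycle of an $\ell$-adic complex equals the Berthelot characteristic cycle of its crystalline companion, with no restriction on $p$, on the dimension or on the ramification. Hence companions match irreducible perverse sheaves and irreducible holonomic arithmetic $\calD$-modules having any prescribed singular support; the lisse case is that of the zero section. As an application, we obtain an involutivity theorem for \'etale sheaves: if the symplectic form has rank $2\rho$ on a component of a characteristic cycle, then the multiplicity of that component is divisible by $p^\rho$. This exponent is optimal.
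\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}
Fix a finite field $k$ of characteristic $p$ and a smooth $k$-scheme $X$. Kedlaya \cite[Theorems~0.1.1 and~0.1.2]{kedlaya2} completed the proof, for such $X$, of Deligne's conjecture on companions \cite[Conjecture~1.2.10]{weil2}: every algebraic lisse $\overline{\QQ}_\ell$-sheaf on $X$ has the same Frobenius polynomials as some overconvergent $F$-isocrystal, and conversely.

Both theories extend to objects with singularities, and each measures the singularities by a cycle on the cotangent bundle $T^*X$. For $\ell \neq p$, the cycle is due to Beilinson \cite{beilinson} and Saito \cite{saito-cc} and is characterized by a formula for vanishing cycles. For $\ell = p$, it is due to Berthelot \cite{berthelot-intro}, who descends an arithmetic $\calD$-module along Frobenius, reduces it modulo $p$, and passes to symbols. We show that under the companion relation these two constructions agree.

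To state this, let an \emph{$\ell$-adic complex} mean a bounded constructible Weil $\overline{\QQ}_\ell$-complex if $\ell \neq p$, and a bounded holonomic complex with Frobenius structure and coefficients in $\overline{\QQ}_p$, in the sense of Abe \cite{abe}, if $\ell = p$. A \emph{perverse object} is a perverse sheaf in the first case and a holonomic module in the second. Write $\CC(\calK)$ for the characteristic cycle of a complex $\calK$. For $\calK$ perverse, write $\SSupp(\calK)$ for its singular support if $\ell \neq p$, and for its characteristic variety if $\ell = p$. Given a field isomorphism $\overline{\QQ}_\ell \cong \overline{\QQ}_{\ell'}$, an $\ell$-adic and an $\ell'$-adic complex are \emph{companions} if, at each closed point, every positive power of Frobenius has the same trace on the two stalks. The following theorem is proved in \S\ref{subsec:main}.

\begin{theorem} \label{T:main}
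Let $\ell, \ell'$ be primes, either of which may equal $p$, and fix an isomorphism $\overline{\QQ}_\ell \cong \overline{\QQ}_{\ell'}$.
\begin{enumerate}
\item[(i)]
If an $\ell$-adic complex $\calK$ and an $\ell'$-adic complex $\calK'$ on $X$ are companions, then $\CC(\calK) = \CC(\calK')$ as cycles on $T^*X$.
\item[(ii)]
For every closed conic subset $\Lambda \subseteq T^*X$, the companion relation is a bijection between the isomorphism classes of irreducible $\ell$-adic and $\ell'$-adic perverse objects $\calK$ with $\SSupp(\calK) \subseteq \Lambda$.
\end{enumerate}
\end{theorem}

Kedlaya's theorem is the case of (ii) in which $\Lambda$ is the zero section, and we use it in the proof of (ii). Part (i) adds information already for lisse objects. Applied to extensions by zero, it says that a lisse sheaf and its crystalline companion have the same characteristic cycle on every smooth partial compactification, however wild the ramification.

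Singular supports in characteristic $0$ are Lagrangian, while in characteristic $p$ they need not be \cite[\S 1.6]{beilinson}. The crystalline description of the cycle shows what survives of involutivity.

\begin{theorem} \label{T:involutive}
Let $\ell \neq p$, and let $\calK$ be a bounded constructible complex on $X_{\overline{k}}$, with coefficients in $\overline{\QQ}_\ell$ or in a finite field of characteristic $\ell$. Let $C$ be an irreducible component of $\CC(\calK)$, and let $2\rho$ be the generic rank of the restriction to $C$ of the symplectic form of $T^*X_{\overline{k}}$. Then the multiplicity of $C$ in $\CC(\calK)$ is divisible by $p^{\rho}$. In particular, every component whose multiplicity is prime to $p$ is Lagrangian.
\end{theorem}

The exponent cannot be increased for any $p$ or $\rho$ (Example~\ref{E:sharp}).

\subsection{Prior results: dimension 1}
On curves, companions were constructed by L.~Lafforgue \cite{lafforgue} and Abe \cite{abe}. The characteristic cycle of a complex on a curve records only its rank and its local conductors; for Berthelot's cycle this is a theorem of Abe--Marmora \cite[\S 2.3]{abe-marmora}, building on work of Garnier. Conductors of companions agree by a twisting argument which goes back to Deligne \cite[\S 9]{deligne-constants}; see \cite[\S 2.4]{kedlaya1} for the crystalline case. Thus Theorem~\ref{T:main} is known in dimension $1$.

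\subsection{Prior results: higher dimension}
Companions of lisse objects are due to Drinfeld \cite{drinfeld} for $\ell, \ell' \neq p$, to Abe--Esnault \cite{abe-esnault} and Kedlaya \cite{kedlaya1} for $\ell = p \neq \ell'$, and to Kedlaya \cite{kedlaya2} for $\ell' = p$. Gabber \cite{fujiwara} showed that intermediate extension respects the companion relation, and Abe--Caro \cite{abe-caro} extended this to $\ell = p$. The existence of companions of perverse objects, with no control of singular supports, follows formally; compare Zheng \cite{zheng}.

For $\ell, \ell' \neq p$, the equality of characteristic cycles is known: see \cite[Lemma~7.6]{pan-zhang-zhang} and the earlier work of Saito--Yatagawa \cite{saito-yatagawa}. In that case both cycles are governed by the Milnor formula, which is not part of Berthelot's construction. For Berthelot's cycle, the index theorem \cite[\S 5.4]{berthelot-intro} determines the intersection number with the zero section. Caro \cite{caro-lagrangian} proved that characteristic varieties are equidimensional, and that they are Lagrangian for log extendable isocrystals. We know of no earlier comparison of the two cycles in dimension greater than $1$ in the presence of wild ramification. The new content of Theorem~\ref{T:main} is this comparison.

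\subsection{Discriminants and projections}
The usual way to compute an \'etale characteristic cycle is to take a pencil of hypersurfaces. This requires pulling back to the blowup of the axis, which meets the singular locus, and we have no direct control of Berthelot's cycle under such a pullback. We do have control under direct images (\S\ref{sec:direct}), by the filtered method of Laumon \cite{laumon} that also underlies Berthelot's index theorem.

We therefore project from one point at a time. On $\PP^n$ the center can be taken where the complexes are lisse, so blowing it up is harmless. A conic cycle on $T^*\PP^n$ defines a divisor in the dual projective space, which we call its discriminant, and projection from a point restricts this divisor to a hyperplane. Induction on $n$ shows that the cycles of two companions have equal discriminants (\S\ref{sec:projective}). As Beilinson observed \cite{beilinson}, the components of a conic cycle become visible in the dual space after a Veronese embedding. This gives equality of the cycles themselves.

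\subsection{Applications}
For Theorem~\ref{T:involutive}, we use that differential operators in characteristic $p$ form an Azumaya algebra over their center \cite{bmr}. Bitoun \cite{bitoun} used the Brauer class of this algebra, and pole orders of differential forms, to prove that the $p$-supports of a holonomic $\calD$-module from characteristic $0$ are Lagrangian for large $p$. In \S\ref{sec:multiplicities} we adapt this idea to bound the power of $p$ in a multiplicity. In the other direction, Theorem~\ref{T:main} yields the formula for Berthelot's cycle under noncharacteristic pullback (Corollary~\ref{C:pullback}).

Deligne stated his conjecture for normal schemes. We do not prove the existence of lisse companions on singular normal schemes; see Remark~\ref{R:normal}.

\section{Background on conic cycles}

This section contains the geometry needed for the induction. No sheaf theory is involved.

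\begin{notation}
Throughout, $k$ has $q = p^s$ elements, $W = W(k)$, and $K = W[1/p]$, which we embed in $\overline{\QQ}_p$. Schemes over $k$ are separated and of finite type, and smooth ones are assumed equidimensional. A scheme over a finite extension $k'$ of $k$ is regarded as a $k$-scheme.
\end{notation}

\subsection{Direct images of cycles}

\begin{defn}
Let $X$ be smooth of dimension $n$. A \emph{cone} in $T^*X$ is a closed conic subset of dimension at most $n$. Let $Z(X)$ be the $\QQ$-vector space with basis the irreducible cones of dimension $n$. For $A, B \in Z(X)$, write $A \equiv B$ if $A$ and $B$ agree outside the zero section. A coherent sheaf $\calG$ supported on a cone has an associated $n$-cycle $[\calG] \in Z(X)$.
\end{defn}

\begin{defn} \label{D:elementary}
A morphism $f\colon X \to Y$ of smooth schemes is \emph{elementary} if it is a closed immersion, or is smooth and projective of relative dimension $1$. Consider the natural maps
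\[
T^*X \stackrel{\alpha}{\longleftarrow} X \times_Y T^*Y \stackrel{\beta}{\longrightarrow} T^*Y.
\]
In the first case $\alpha$ is a surjection of vector bundles, and in the second it is the inclusion of a Cartier divisor.

A cone $\Lambda \subseteq T^*X$ is \emph{$f$-admissible} if $\alpha^{-1}(\Lambda)$ has dimension at most $\dim Y$ outside the zero section. Then $f_\circ \Lambda := \beta(\alpha^{-1}(\Lambda))$ is a cone. For $A \in Z(X)$ supported on $\Lambda$, define $f_! A \in Z(Y)$ by forming $\beta_* \alpha^* A$ outside the zero section and taking the closure. Here $\alpha^*$ is a flat pullback or a proper intersection with a divisor.

If $f$ is a closed immersion, every cone is $f$-admissible. If moreover $\dim Y > \dim X$, then $f_!$ takes distinct basis elements to distinct basis elements, none of which lies in the zero section.
\end{defn}

\begin{lemma} \label{L:coherent}
Let $f$ be elementary, let $\calG$ be a coherent sheaf supported on an $f$-admissible cone $\Lambda$, and let $\calL$ be a line bundle on $X \times_Y T^*Y$. Then the cohomology sheaves $\calH^i$ of $R\beta_*(\calL \otimes L\alpha^* \calG)$ are supported on $f_\circ \Lambda$, and $\sum_i (-1)^i [\calH^i] \equiv f_! [\calG]$.
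\end{lemma}
\begin{proof}
The assertion on supports is clear. Remove the zero sections. The cohomology sheaves of $L\alpha^* \calG$ then have support of dimension at most $\dim Y$, and the alternating sum of their cycles in this dimension is $\alpha^*[\calG]$. For flat $\alpha$ this is immediate, and for a divisor it is \cite[Lemma~A.2.7]{fulton}. For a coherent sheaf with support of dimension at most $\dim Y$, formation of this cycle commutes with $\beta_*$, and the higher direct images have support of smaller dimension.
\end{proof}

\subsection{Discriminants} \label{subsec:disc}

\begin{hypothesis}
Throughout \S\ref{subsec:disc}, let $P = \PP^n_{k'}$, where $n \geq 1$ and $k'$ is a finite extension of $k$. Let $P^\vee$ be the dual projective space.
\end{hypothesis}

\begin{defn}
Identify the space of lines in $T^*P$ with the variety of pairs $(x,H) \in P \times P^\vee$ such that $x \in H$, and let $\pi$ be its projection to $P^\vee$. A cone $\Lambda$ determines a closed subset $\PP(\Lambda)$ of this variety, of dimension at most $n-1$. The \emph{discriminant} is the linear map from $Z(P)$ to $\QQ$-divisors on $P^\vee$ given on irreducible cones by
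\[
\disc(C) := \pi_* [\PP(C)].
\]
It kills the zero section and commutes with extension of $k'$.
\end{defn}

The following is a version of Beilinson's Veronese argument \cite[\S 4]{beilinson}.

\begin{lemma} \label{L:Veronese}
Let $v\colon P \to \PP^N_{k'}$ be the embedding by cubic forms. Then the map $A \mapsto \disc(v_! A)$ is injective on $Z(P)$.
\end{lemma}
\begin{proof}
We may work over an algebraic closure. Let $C_1, \dots, C_t$ be distinct irreducible cones of dimension $n$. The variety $Q_i := \PP(v_\circ C_i)$ is irreducible of dimension $N-1$. It consists of the pairs $(x,g)$, with $g$ a nonzero cubic form up to scalars, such that $g(x) = 0$ and $dg(x) \in C_i$.

Cubic forms surject onto the direct sum of the spaces of $1$-jets at any two distinct points. Hence for all $i,j$, the triples $(x,y,g)$ with $x \neq y$, $(x,g) \in Q_i$ and $(y,g) \in Q_j$ form a set of dimension at most
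\[
2n + (N+1) - 2(n+1) - 1 = N-2.
\]
Also $\dim(Q_i \cap Q_j) \leq N-2$ for $i \neq j$. For a general point $(x,g)$ of $Q_i$, the fiber of $Q_i$ over $g$ is therefore a single point, and $g \notin \pi(Q_j)$ for $j \neq i$. So the divisors $\pi_*[Q_i]$ are nonzero multiples of distinct prime divisors.
\end{proof}

\begin{defn} \label{D:projection}
Suppose that $n \geq 2$ and $z \in P(k')$. Let $b\colon \widetilde{P} \to P$ be the blowup at $z$, and let $f\colon \widetilde{P} \to P' \cong \PP^{n-1}_{k'}$ be the projection from $z$, which is elementary. If a cone $\Lambda \subseteq T^*P$ contains no nonzero covector at $z$, let $\widetilde{\Lambda} \subseteq T^*\widetilde{P}$ be the union of the zero section with the part of $\Lambda$ lying over $P \setminus \{z\}$. This is again a cone. For $A \in Z(P)$ supported on $\Lambda$, let $\widetilde{A}$ be the unique element of $Z(\widetilde{P})$ supported on $\widetilde{\Lambda}$ which agrees with $A$ over $P \setminus \{z\}$.
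\end{defn}

\begin{lemma} \label{L:projection}
Suppose that $n \geq 2$. Let $U \subseteq P$ be a dense open subset, let $\Lambda$ be a cone, and let $A \in Z(P)$ be supported on $\Lambda$ with $\disc(A) \neq 0$. After a finite extension of $k'$, there is a point $z \in U(k')$ such that $\Lambda$ contains no nonzero covector at $z$, the cone $\widetilde{\Lambda}$ is $f$-admissible, and $\disc(f_! \widetilde{A}) \neq 0$.
\end{lemma}
\begin{proof}
Work over an algebraic closure. On each irreducible component of $\PP(\Lambda)$, choose a point $(x_i, H_i)$. Remove from $U$ the hyperplanes $H_i$ and the image of $\PP(\Lambda)$ in $P$; the latter has dimension at most $n-1$.

For $z \in U$, let $z^\perp \subset P^\vee$ be the set of hyperplanes through $z$. It is the dual space of $P'$. Since $H_i \notin z^\perp$, the divisor $\pi^* z^\perp$ contains no component of $\PP(\Lambda)$. Over $P \setminus \{z\}$, this divisor is the projectivization of the image of the map $\alpha$ attached to $f$: a covector at $x$ comes from $P'$ exactly when the corresponding hyperplane contains the line through $x$ and $z$. Hence $\widetilde{\Lambda}$ is $f$-admissible, and the projection formula gives
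\begin{equation} \label{eq:restrict}
\disc(f_! \widetilde{A}) = \disc(A)|_{z^\perp}.
\end{equation}

As $n \geq 2$, infinitely many points $H \in P^\vee$ lie on exactly one component of $\disc(A)$. Only finitely many hyperplanes miss $U$, so we may choose such an $H$ together with $z \in H \cap U$. Then $H \in z^\perp$, and the right side of \eqref{eq:restrict} is nonzero near $H$.
\end{proof}

\section{Coefficient objects}

We next collect the facts that we use about companions and about the two characteristic cycles.

\subsection{The companion relation for complexes}

\begin{defn}
We refer to $\ell$-adic complexes as \emph{\'etale} if $\ell \neq p$ and as \emph{crystalline} if $\ell = p$. For the latter we use the formalism of \cite[\S\S 1--2]{abe}. If $X$ is the special fiber of a smooth projective formal $W$-scheme $\frakX$, a crystalline perverse object on $X$ is given by an overholonomic $\calD^\dagger_{\frakX,\QQ}$-module with a $q$-Frobenius structure and a $K$-linear action of a finite extension $L \subset \overline{\QQ}_p$ of $K$. Direct image along a morphism of such formal schemes is Berthelot's functor $f_+$.

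In both theories we write $f^*$ for the pullback and $f_!$ for the direct image with proper support. We place lisse sheaves and overconvergent $F$-isocrystals $\calE$ on a smooth scheme of dimension $d$ so that $\calE[d]$ is perverse, and call both \emph{lisse objects}. Every complex has lisse cohomology on a dense open subset of a smooth scheme.
\end{defn}

\begin{remark} \label{R:functorial}
Companions remain companions under $f^*$ and tensor products. They also remain companions under $f_!$, by base change and the trace formula (see \cite[\S A.3]{abe} in the crystalline case). Since Frobenius is invertible, the traces of its powers determine the Euler characteristic of a stalk. So these Euler characteristics agree for companions.
\end{remark}

\begin{prop} \label{P:existence}
For any isomorphism $\overline{\QQ}_\ell \cong \overline{\QQ}_{\ell'}$, the companion relation is a bijection between the isomorphism classes of irreducible $\ell$-adic and $\ell'$-adic perverse objects on $X$. Consequently, every complex has a companion, and every perverse object has a perverse companion.
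\end{prop}
\begin{proof}
An irreducible perverse object is the intermediate extension of $\calE[\dim V]$, for an irreducible lisse object $\calE$ on a smooth connected locally closed subscheme $V$ (see \cite[\S 1.4]{abe-caro} in the crystalline case). After a constant twist, $\calE$ has determinant of finite order. By \cite[Theorem~0.1.1]{kedlaya2}, it is then pure, its Frobenius polynomials are defined over a number field, and it has an irreducible companion. The intermediate extensions of such companions are again companions; this is local on $X$, and is proved in \cite{fujiwara} and \cite[\S 4.3]{abe-caro}.

By Chebotarev density (see \cite[\S A.4]{abe} in the crystalline case), the traces determine an irreducible perverse object up to isomorphism. The first assertion follows by symmetry. For the others, take direct sums of shifts of irreducible objects.
\end{proof}

\subsection{\'Etale characteristic cycles}

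\begin{defn}
Let $\calK$ be an \'etale complex on a smooth scheme $X$. Choose a model of $\calK$ on $X_{\overline{k}}$ over the ring of integers of a finite extension of $\QQ_\ell$, and let $\overline{\calK}$ be its derived reduction modulo a uniformizer. Saito's cycle $\CC(\overline{\calK})$ is supported on Beilinson's cone $\SSupp(\overline{\calK})$ and is independent of the model \cite[\S 5]{uyz}. The Weil structure shows that it descends to a cycle $\CC(\calK) \in Z(X)$.

We say that a cone $\Lambda$ \emph{bounds} $\calK$ if $\SSupp(\overline{\calK}) \subseteq \Lambda_{\overline{k}}$ for some model. If $\calK$ is perverse, the model can be chosen with $\overline{\calK}$ perverse. Then $\SSupp(\overline{\calK})$ is the support of $\CC(\overline{\calK})$ \cite[Proposition~5.14]{saito-cc}, and we denote its image in $T^*X$ by $\SSupp(\calK)$.
\end{defn}

\begin{defn} \label{D:conductor}
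For a complex on a smooth curve, let $r$ be its generic rank, $r_x$ the rank of its stalk at a closed point $x$, and $\Sw_x$ its Swan conductor at $x$. All three are alternating sums. In the crystalline case, $\Sw_x$ is the irregularity of the underlying isocrystal divided by $[L:K]$. Put $a_x := r - r_x + \Sw_x$.
\end{defn}

\begin{prop}[Beilinson, Saito] \label{P:etale}
The cycle $\CC(\calK)$ is additive in $\calK$ and commutes with \'etale pullback. It also has the following properties.
\begin{enumerate}
\item[(a)]
Over an open set on which $\overline{\calK}$ has locally constant cohomology, $\SSupp(\overline{\calK})$ lies in the zero section.
\item[(b)]
On a connected curve, $\CC(\calK) = -r[T^*_X X] - \sum_x a_x [T^*_x X]$.
\item[(c)]
Let $f\colon X \to Y$ be a closed immersion of smooth schemes, or an elementary morphism of smooth projective schemes. If $\calK$ is bounded by an $f$-admissible cone, then $\CC(f_! \calK) \equiv f_! \CC(\calK)$.
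\end{enumerate}
\end{prop}
\begin{proof}
See \cite[\S 2]{beilinson} and \cite[Lemmas~5.11 and~5.13]{saito-cc} for everything except the second case of (c). That case follows from \cite[Theorem~2.2.5]{saito-direct}, which gives the direct image formula for a morphism of smooth projective schemes whenever $\dim f_\circ \SSupp(\overline{\calK}) \leq \dim Y$.
\end{proof}

\subsection{Crystalline characteristic cycles}

\begin{defn} \label{D:mod p}
For $X$ smooth, write $\calD_X := \calD_X^{(0)}$ for the sheaf of crystalline differential operators. A coherent $\calD_X$-module $\calG$ has a good filtration, whose associated graded module is a coherent sheaf on $T^*X$. Let $\Car(\calG)$ be its support. If this is a cone, let $[\calG] \in Z(X)$ be its cycle.

Let $F$ be the $q$-Frobenius, and fix a positive multiple $m$ of $s$. Pullback along $F^{m/s}$ is an equivalence from coherent $\calD_X$-modules to coherent $\calD_X^{(m)}$-modules \cite[\S 2.3]{berthelot2}. We use it to define $\Car(\calG)$ and $[\calG]$ for the latter. In a short exact sequence, characteristic varieties combine by union and cycles add.
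\end{defn}

\begin{defn} \label{D:model}
Let $\frakX$ be a smooth formal $W$-scheme with special fiber $X$, and let $\calM$ be a coherent $\calD^\dagger_{\frakX,\QQ}$-module with Frobenius structure. A \emph{model} of $\calM$ is a coherent $\Dhat^{(m)}_{\frakX,\QQ}$-module $\calN$ admitting isomorphisms
\begin{equation} \label{eq:model}
\calD^\dagger_{\frakX,\QQ} \otimes \calN \cong \calM, \qquad \Dhat^{(m+s)}_{\frakX,\QQ} \otimes \calN \cong F^* \calN.
\end{equation}
By Frobenius descent \cite[Th\'eor\`eme~4.5.4]{berthelot2}, there is an exact functor assigning a model to $\calM$. Any two models are isomorphic. Indeed, they become isomorphic at level $m+as$ for some $a$. By \eqref{eq:model} their pullbacks along $F^a$ are then isomorphic, and this pullback is an equivalence of categories.

Choose a $p$-torsion-free coherent $\Dhat^{(m)}_{\frakX}$-module $\calN^\circ$ with $\calN^\circ_\QQ = \calN$. Berthelot's \emph{characteristic variety} is $\Car(\calM) := \Car(\calN^\circ/p)$. It is a cone if $\calM$ is overholonomic \cite{caro-overholonomic}, and then we put $[\calM] := [\calN^\circ/p]$. Neither depends on $\calN^\circ$ or on $m$ \cite[\S\S 5.2, 5.4]{berthelot-intro}. For a crystalline complex $\calM$ with coefficients in $L$, realized on $\frakX$, put
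\[
\CC(\calM) := \frac{1}{[L:K]} \sum_i (-1)^i [\calH^i(\calM)].
\]
A cone \emph{bounds} $\calM$ if it contains every $\Car(\calH^i(\calM))$.
\end{defn}

\begin{remark} \label{R:local}
If $X$ is not given with a lift, the definition is made locally. For $X$ affine, choose a closed immersion into $\AAA^N_k$ with $N > \dim X$, and lift it to a closed immersion $i\colon \frakX \to \widehat{\AAA}^N_W$ of smooth formal schemes. Let $j\colon X \to \PP^N_k$ be the induced immersion. By the Berthelot--Kashiwara theorem \cite[\S 5.3]{berthelot-intro}, the restriction of $j_! \calM$ to $\widehat{\AAA}^N_W$ is the image under $i_+$ of a holonomic complex on $\frakX$. This complex is the realization of $\calM$ on $\frakX$. Our proof of Theorem~\ref{T:main} applies to any such choices, so it shows in particular that the local cycles are independent of them and glue.
\end{remark}

\begin{prop}[Berthelot, Abe--Marmora, Caro] \label{P:crystalline}
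The cycle $\CC(\calM)$ is additive in $\calM$ and commutes with \'etale pullback on $\frakX$. It also has the following properties.
\begin{enumerate}
\item[(a)]
Over an open set on which $\calM$ has lisse cohomology, $\calM$ is bounded by the zero section.
\item[(b)]
On a connected curve, $\CC(\calM) = -r[T^*_X X] - \sum_x a_x [T^*_x X]$.
\item[(c)]
If $\calM$ is perverse, then $\Car(\calM)$ is the support of $\CC(\calM)$.
\end{enumerate}
\end{prop}
\begin{proof}
For additivity, see \cite[\S 5.4]{berthelot-intro}. Each step of Definition~\ref{D:model} commutes with \'etale pullback. For (a), a convergent $F$-isocrystal is its own model and has a lattice $\calN^\circ$ which is coherent over $\calO_\frakX$ \cite[\S 3.1]{berthelot-trento}.

For (b), by additivity it suffices to treat modules supported at a point, for which the formula is immediate, and direct images $j_+$ of overconvergent $F$-isocrystals on dense open subsets. For the latter, the stalks at the missing points have Euler characteristic $0$, and the multiplicity of $T^*_x X$ is the rank plus the irregularity \cite[\S 2.3]{abe-marmora}. Part (c) is the equidimensionality theorem of \cite{caro-lagrangian}.
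\end{proof}

\section{Direct images of arithmetic \texorpdfstring{$\calD$}{D}-modules} \label{sec:direct}

We now prove the crystalline counterpart of Proposition~\ref{P:etale}(c). Berthelot's cycle is the result of two specializations, first modulo $p$ and then to an associated graded module. Direct images can create torsion at both stages, and we check that its contributions cancel as cycles.

\subsection{Specialization}

\begin{defn}
For $Y$ smooth, let $\calR_Y := \bigoplus_{j \geq 0} \calD_{Y, \leq j} \hbar^j$ be the Rees algebra of the order filtration on $\calD_Y$. Its quotient by $\hbar$ is the algebra of functions on $T^*Y$. Coherent graded $\calR_Y$-modules without $\hbar$-torsion are the Rees modules of coherent $\calD_Y$-modules with good filtration.
\end{defn}

\begin{lemma} \label{L:specialization}
Let $\frakY$ be a smooth formal $W$-scheme with special fiber $Y$. Let $(\calA, t)$ be either $(\Dhat^{(m)}_\frakY, p)$ or $(\calR_Y, \hbar)$. In the second case, use graded modules and interpret $\Car$ as the support. Let $G$ be a bounded complex of $\calA$-modules with coherent cohomology, put $\overline{G} := (\calA/t) \otimes^L_\calA G$, and let $G^i_0$ be the quotient of $\calH^i(G)$ by its $t$-power torsion.

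If a cone $\Lambda$ contains every $\Car(\calH^i(\overline{G}))$, then it contains every $\Car(G^i_0/t)$, and
\[
\sum_i (-1)^i [G^i_0/t] = \sum_i (-1)^i [\calH^i(\overline{G})].
\]
\end{lemma}
\begin{proof}
Let $\calT^i \subseteq \calH^i(G)$ be the $t$-power torsion. It is coherent and killed by a power of $t$. There are exact sequences
\begin{gather*}
0 \to \calH^i(G)/t \to \calH^i(\overline{G}) \to \calT^{i+1}[t] \to 0, \\
0 \to \calT^i/t \to \calH^i(G)/t \to G^i_0/t \to 0.
\end{gather*}
So all of these modules have characteristic variety in $\Lambda$. The same holds for each $t^j \calT^i/t^{j+1}\calT^i$, which is a quotient of $\calT^i/t$. By d\'evissage, the cycle extends additively to finite successive extensions of such modules. The exact sequence
\[
0 \to \calT^i[t] \to \calT^i \stackrel{t}{\to} \calT^i \to \calT^i/t \to 0
\]
then gives $[\calT^i[t]] = [\calT^i/t]$. Hence the torsion terms cancel in the alternating sum.
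\end{proof}

\subsection{The direct image formula}

\begin{lemma} \label{L:Laumon}
Let $f\colon X \to Y$ be elementary, and let $\calG$ be a coherent $\calD_X$-module whose characteristic variety lies in an $f$-admissible cone $\Lambda$. Then the modules $\calH^i(f_+ \calG)$ have characteristic variety in $f_\circ \Lambda$, and $\sum_i (-1)^i [\calH^i(f_+ \calG)] \equiv f_! [\calG]$.
\end{lemma}
\begin{proof}
We follow \cite{laumon}; the argument does not involve the characteristic. The claim is local on $Y$, so we may assume that $Y$ lifts. Choose a good filtration on $\calG$, with Rees module $\calR(\calG)$. Let $\calR_{Y \leftarrow X}$ be the Rees module of the transfer bimodule, and put
\[
G := Rf_*\bigl(\calR_{Y \leftarrow X} \otimes^L_{\calR_X} \calR(\calG)\bigr).
\]
This complex is bounded. It has coherent cohomology, as one sees by resolving $\calR(\calG)$ by modules induced from coherent $\calO_X$-modules and using the properness of $f$.

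Setting $\hbar = 1$, which is exact on graded modules, turns $G$ into $f_+ \calG$. So the quotient of $\calH^i(G)$ by its torsion is the Rees module of a good filtration on $\calH^i(f_+ \calG)$. The derived reduction of $G$ modulo $\hbar$ is $R\beta_*(\omega_{X/Y} \otimes L\alpha^* \operatorname{gr} \calG)$. Now apply Lemmas~\ref{L:coherent} and~\ref{L:specialization}.
\end{proof}

\begin{prop} \label{P:direct}
Let $f\colon \frakX \to \frakY$ be a morphism of smooth formal $W$-schemes whose special fiber is elementary. Let $\calM$ be a crystalline complex on $\frakX$ bounded by an $f$-admissible cone. Then $\CC(f_+ \calM) \equiv f_! \CC(\calM)$.
\end{prop}
\begin{proof}
By additivity we may assume that $\calM$ is a module. Choose $\calN$ and $\calN^\circ$ as in Definition~\ref{D:model}. Write $f_+^{(m)}$ for the direct image at level $m$. Since $f$ is proper, this functor has the following properties \cite[\S\S 2.4, 3.5, 4.3]{berthelot-intro}, \cite[Th\'eor\`eme~3.4.4]{berthelot2}.
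\begin{itemize}
\item It preserves boundedness and coherence.
\item It commutes with derived reduction modulo $p$ and with Frobenius pullback.
\item On coherent complexes with $p$ inverted, it commutes with extension of scalars to a higher level and to $\calD^\dagger_\QQ$.
\end{itemize}
These extensions of scalars are flat, and $F^*$ is exact. It follows from \eqref{eq:model} that $\calH^i(f_+^{(m)} \calN)$ is a model of $\calH^i(f_+ \calM)$.

Put $G := f_+^{(m)} \calN^\circ$. In the notation of Lemma~\ref{L:specialization}, $G^i_0$ is a lattice in this model, so $[\calH^i(f_+ \calM)] = [G^i_0/p]$. Let $\calG$ be the $\calD_X$-module corresponding to $\calN^\circ/p$. Then $\overline{G} = f_+^{(m)}(\calN^\circ/p)$ is the pullback of $f_+ \calG$ along $F^{m/s}$. Lemmas~\ref{L:Laumon} and~\ref{L:specialization} give
\[
\sum_i (-1)^i [\calH^i(f_+ \calM)] = \sum_i (-1)^i [\calH^i(f_+ \calG)] \equiv f_! [\calG] = f_! [\calM]. \qedhere
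\]
\end{proof}

\section{Companions on projective space} \label{sec:projective}

We can now compare the two cycles on projective space, using the standard formal lift on the crystalline side.

\setcounter{theorem}{0}
\begin{hypothesis}
Throughout \S\ref{sec:projective}, let $P = \PP^n_{k'}$ with $n \geq 1$ and $k'$ finite over $k$. Let $\calK$ be an \'etale complex on $P$, let $\calM$ be a crystalline companion of $\calK$, and put
\[
\delta(\calK, \calM) := \CC(\calK) - \CC(\calM) \in Z(P).
\]
Formation of $\delta$ commutes with finite extension of $k'$, since this is an \'etale pullback.
\end{hypothesis}

\subsection{The projective line}

\begin{lemma} \label{L:line}
If $n = 1$, then $\delta(\calK, \calM) = 0$.
\end{lemma}
\begin{proof}
The generic ranks agree by Remark~\ref{R:functorial}. By Propositions~\ref{P:etale}(b) and~\ref{P:crystalline}(b), it remains to compare the numbers $a_x$. We recall Deligne's argument.

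Let $S$ be a finite set outside which both complexes have lisse cohomology. Extend $k'$ so that its points are rational. In both theories, the Grothendieck--Ogg--Shafarevich formula (see \cite[\S 2.4]{kedlaya1}) gives the global Euler characteristic as
\[
[k':k] \Bigl( 2r - \sum_{y \in S} a_y \Bigr).
\]
Applying Remark~\ref{R:functorial} to $P \to \Spec k$, we see that $\sum_{y \in S} a_y$ is the same for $\calK$ and $\calM$.

Fix $x \in S$. Choose a positive integer $d$ prime to $p$ which exceeds all ramification breaks of the generic cohomology objects of both complexes. Choose a rational function $g$ with a pole of order $d$ at each point of $S \setminus \{x\}$ and no other pole. Tensor $\calK$ with the Artin--Schreier sheaf of $g$, and $\calM$ with the companion Dwork isocrystal, both extended by zero. On each side, $a_x$ is unchanged and $a_y$ becomes $r(d+1)$ for $y \in S \setminus \{x\}$. The previous paragraph, applied to the twists, shows that the two values of $a_x$ agree.
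\end{proof}

\subsection{Induction on the dimension}

\begin{lemma} \label{L:disc}
We have $\disc(\delta(\calK, \calM)) = 0$.
\end{lemma}
\begin{proof}
We induct on $n$, for all $k'$ at once. The case $n = 1$ is Lemma~\ref{L:line}. Suppose that $n \geq 2$ and that $A := \delta(\calK, \calM)$ has nonzero discriminant. Choose a reduction $\overline{\calK}$ and a cone $\Lambda$ which contains the image of $\SSupp(\overline{\calK})$ and bounds $\calM$. Choose a dense open subset $U$ on which $\overline{\calK}$ has locally constant cohomology and $\calM$ has lisse cohomology.

After extending $k'$, take $z \in U(k')$ as in Lemma~\ref{L:projection}, and let $b$ and $f$ be as in Definition~\ref{D:projection}. Lifting $z$ to a point over $W(k')$ lifts $b$ and $f$ to morphisms of smooth projective formal schemes.

Over $P \setminus \{z\}$, the morphism $b$ is an isomorphism. Over $U$, the complexes $b^* \calK$ and $b^* \calM$ are bounded by the zero section, by Propositions~\ref{P:etale}(a) and~\ref{P:crystalline}(a). So both complexes are bounded by $\widetilde{\Lambda}$, and
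\[
\CC(b^* \calK) - \CC(b^* \calM) = \widetilde{A}.
\]
The complexes $f_! b^* \calK$ and $f_! b^* \calM$ on $\PP^{n-1}_{k'}$ are companions. By Propositions~\ref{P:etale}(c) and~\ref{P:direct},
\[
\delta(f_! b^* \calK, f_! b^* \calM) \equiv f_! \widetilde{A}.
\]
The left side has discriminant zero by the induction hypothesis. The right side has nonzero discriminant by the choice of $z$, a contradiction.
\end{proof}

\begin{prop} \label{P:projective}
We have $\CC(\calK) = \CC(\calM)$.
\end{prop}
\begin{proof}
Let $v$ be the embedding by cubic forms, which lifts to $W(k')$. The complexes $v_! \calK$ and $v_! \calM$ are companions. By Propositions~\ref{P:etale}(c) and~\ref{P:direct}, we have $\delta(v_! \calK, v_! \calM) \equiv v_! \delta(\calK, \calM)$. This cycle has discriminant zero by Lemma~\ref{L:disc}, so $\delta(\calK, \calM) = 0$ by Lemma~\ref{L:Veronese}.
\end{proof}

\section{Multiplicities in characteristic \texorpdfstring{$p$}{p}} \label{sec:multiplicities}

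In this section we prove the analogue of Theorem~\ref{T:involutive} for coherent $\calD_X$-modules. We work over $\overline{k}$, and all differentials are taken over $\overline{k}$.

\subsection{Splitting a Weyl algebra}

\begin{lemma} \label{L:split}
Let $V$ be a discrete valuation ring essentially of finite type over $\overline{k}$, with fraction field $E$ and residue field $\kappa$. Let $h \in V$ be a nonzero nonunit. Let $a_1, \dots, a_n \in V^\times$ and $b_1, \dots, b_n \in V$. Let $B$ be the $E$-algebra with generators $x_i, y_i$ and relations
\[
[x_i, x_j] = [y_i, y_j] = 0, \qquad [y_i, x_j] = \delta_{ij} h, \qquad x_i^p = a_i, \qquad y_i^p = b_i.
\]
Then $B$ is central simple of degree $p^n$. If $B$ is split, then the image of $\sum_i db_i \wedge da_i$ in $\Omega^2_\kappa$ is zero.
\end{lemma}
\begin{proof}
The element $w_i := -x_i y_i/h$ satisfies $w_i^p - w_i = -a_i b_i/h^p$ and $x_i w_i x_i^{-1} = w_i + 1$. So $B$ is the tensor product of the cyclic algebras $[-a_i b_i/h^p, a_i)$.

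Let $\mathsf{C}$ be the Cartier operator. There is an isomorphism
\[
\coker\bigl(\mathsf{C}^{-1} - 1\colon \Omega^1_E \to \Omega^1_E/dE\bigr) \cong \Br(E)[p]
\]
taking $c \dlog a$ to the class of $[c,a)$ \cite[\S 9.2]{gille-szamuely}. Put $\theta := \sum_i b_i\, da_i$. If $B$ is split, it follows that there is a closed form $\zeta \in \Omega^1_E$ with
\begin{equation} \label{eq:Cartier}
h^{-p} \theta = \zeta - \mathsf{C} \zeta.
\end{equation}

Let $\nu$ be the valuation. Choose a uniformizer $u_0$, and units $u_1, \dots, u_d$ lifting a separating transcendence basis of $\kappa$. Extend $\nu$ to differential forms by taking the least valuation of a coefficient in the basis of wedge products of the $\dlog u_j$. Exterior differentiation does not decrease $\nu$.

Each $g \in E$ is uniquely a sum $\sum_I g_I^p u^I$ over $I \in \{0, \dots, p-1\}^{d+1}$, and $\nu(g)$ is the least valuation of a term. On closed $1$-forms, $\mathsf{C}$ replaces each coefficient $g$ by $g_0$. Therefore $\nu(\mathsf{C}\zeta) \geq \nu(\zeta)/p$.

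Put $e := \nu(h) > 0$. If $\nu(\zeta) < -pe$, the right side of \eqref{eq:Cartier} has valuation $\nu(\zeta)$, whereas the left side has valuation at least $-pe$. So $\nu(\zeta) \geq -pe$ and $\nu(\mathsf{C}\zeta) \geq -e$. Differentiating \eqref{eq:Cartier} gives $d\theta = -h^p\, d(\mathsf{C}\zeta)$, whence $\nu(d\theta) \geq (p-1)e > 0$. In particular, the coefficients of $\dlog u_i \wedge \dlog u_j$ in $d\theta$ for $i,j \geq 1$ vanish in $\kappa$. These are the coefficients of the image of $d\theta$ in $\Omega^2_\kappa$.
\end{proof}

\begin{lemma} \label{L:inseparable}
Let $\kappa/\kappa_0$ be a finite extension of finitely generated fields over $\overline{k}$. If an element of $\Omega^2_{\kappa_0}$ of rank $2\rho$ maps to zero in $\Omega^2_\kappa$, then $p^\rho$ divides $[\kappa:\kappa_0]$.
\end{lemma}
\begin{proof}
Put $\Omega := \kappa \otimes_{\kappa_0} \Omega^1_{\kappa_0}$, and let $J$ be the kernel of $\Omega \to \Omega^1_\kappa$. The given element lies in $J \wedge \Omega$, so $\dim J \geq \rho$. Since $\Omega$ and $\Omega^1_\kappa$ have the same dimension, $\dim J = \dim \Omega^1_{\kappa/\kappa_0}$. Hence $p^{\dim J} = [\kappa : \kappa_0 \kappa^p]$, which divides $[\kappa:\kappa_0]$.
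\end{proof}

\subsection{Divisibility of multiplicities}

\begin{prop} \label{P:divisible}
Let $X$ be smooth of dimension $n$ over $\overline{k}$, and let $\calG$ be a coherent $\calD_X$-module. Let $C$ be an irreducible component of $\Car(\calG)$ of dimension $n$, on which the symplectic form has generic rank $2\rho$. Then the multiplicity $\mu$ of $C$ in $\operatorname{gr} \calG$ is divisible by $p^\rho$.
\end{prop}
\begin{proof}
We may assume that $X = \Spec O$ has \'etale coordinates $x_1, \dots, x_n$, none of which vanishes identically on $C$. The Rees algebra $R$ of $\calD_X$ is generated by $O$, $\hbar$ and the elements $y_i := \hbar \partial_i$. It is free over the central subring
\[
Z := O^p[\hbar, y_1^p, \dots, y_n^p],
\]
with basis the monomials in the $x_i$ and $y_i$ having all exponents less than $p$. The ring $Z/\hbar$ consists of the $p$-th powers of functions on $T^*X$.

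Let $\frakp \subset Z$ be the prime under the generic point of $C$. Its residue field is $\kappa_0 = \overline{k}(C)^p$, which has index $p^n$ in $\overline{k}(C)$. Put $a_i := x_i^p$ and $b_i := y_i^p$. The Frobenius isomorphism $\overline{k}(C) \cong \kappa_0$ carries the restriction of the symplectic form to $\sum_i db_i \wedge da_i \in \Omega^2_{\kappa_0}$. So this element has rank $2\rho$.

Let $M$ be the Rees module of a good filtration on $\calG$. It is finite over $Z$ and has no $\hbar$-torsion, and $M_\frakp/\hbar$ has length $\mu p^n$ over $Z_\frakp$. Thus $M_\frakp$ has dimension $1$, and \cite[Lemma~A.2.7]{fulton} gives
\begin{equation} \label{eq:length}
\mu p^n = \sum_\frakq \operatorname{length}_{Z_\frakq}(M_\frakq) \cdot \operatorname{length}(S_\frakq/\hbar), \qquad S_\frakq := Z_\frakp/\frakq.
\end{equation}
Here $\frakq$ runs over the minimal primes of the support of $M_\frakp$, none of which contains $\hbar$.

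Fix $\frakq$, and let $E_0$ be the fraction field of $S_\frakq$. The algebra $R \otimes_Z E_0$ has the presentation of Lemma~\ref{L:split} with $h = \hbar$, so it is central simple of degree $p^n$. Let $p^a$ be its index. Its simple module has dimension $p^{n+a}$ over $E_0$. Filtering $M_\frakq$ by powers of $\frakq$, we deduce that
\begin{equation} \label{eq:first factor}
p^{n+a} \text{ divides } \operatorname{length}_{Z_\frakq}(M_\frakq).
\end{equation}

Choose a splitting field $E$ of degree $p^a$ over $E_0$. The normalization $S'$ of $S_\frakq$ in $E$ is finite over $S_\frakq$. Computing the length of $S'/\hbar$ over $S_\frakq$ in two ways, we obtain
\[
p^a \operatorname{length}(S_\frakq/\hbar) = \sum_\nu \nu(\hbar) [\kappa_\nu : \kappa_0].
\]
Here $\nu$ runs over the normalized valuations at the maximal ideals of $S'$, and $\kappa_\nu$ is the residue field. By Lemmas~\ref{L:split} and~\ref{L:inseparable}, each $[\kappa_\nu:\kappa_0]$ is divisible by $p^\rho$. Together with \eqref{eq:first factor}, this shows that each term of \eqref{eq:length} is divisible by $p^{n+\rho}$.
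\end{proof}

\section{Companions and corollaries}

It remains to pass from projective space to a general smooth scheme, and to transfer results between the two theories.

\subsection{Proof of the main theorems} \label{subsec:main}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For (i), first let $\calK$ be \'etale and let $\calM$ be a crystalline companion. The claim is local, so we may take $X$ affine and choose $i$ and $j$ as in Remark~\ref{R:local}. The complexes $j_! \calK$ and $j_! \calM$ on $\PP^N_k$ are companions, so their cycles agree by Proposition~\ref{P:projective}. Restrict to $\AAA^N_k$ and apply Propositions~\ref{P:etale}(c) and~\ref{P:direct} to $i$. This gives $i_! \CC(\calK) \equiv i_! \CC(\calM)$, and hence $\CC(\calK) = \CC(\calM)$ by the last sentence of Definition~\ref{D:elementary}.

If the two companions are both \'etale or both crystalline, Proposition~\ref{P:existence} provides a common companion of the other kind, and we apply the previous case twice.

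For (ii), recall that in both theories $\SSupp(\calK)$ is the support of $\CC(\calK)$ when $\calK$ is perverse; in the crystalline case this is Proposition~\ref{P:crystalline}(c). By (i), the bijection of Proposition~\ref{P:existence} therefore preserves $\SSupp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:involutive}]
We may assume that $X$ is affine and, by the definition of $\CC$, that the coefficients are finite. Then the cohomology sheaves of $\calK$ are defined over a finite extension of $k$. The asserted divisibility is additive. So after enlarging $k$, it suffices to treat the extension by zero of a local system along an immersion $u\colon V \to X$, with $V$ smooth and connected.

A modular representation of a finite group is, in the Grothendieck group, the reduction of a virtual representation in characteristic $0$ \cite[\S 16.1]{serre}. We may thus replace $\calK$ with $u_! \calE$, where $\calE$ is a lisse $\overline{\QQ}_\ell$-sheaf with finite monodromy.

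Let $\calE'$ be a crystalline companion of $\calE$; in this case it is the unit-root isocrystal attached to the same representation of a finite group. It has coefficients in a finite extension $L_0$ of $\QQ_p$. Enlarge $k$ so that it contains the residue field of $L_0$. Then $L := L_0 K$ is totally ramified over $K$. Let $\varpi$ be a uniformizer of $L$.

For each cohomology module of $u_! \calE'$, choose a model with its action of $L$, and in it a lattice $\calN_i^\circ$ stable under the ring of integers of $L$. The module $\calN_i^\circ/p$ is a successive extension of $[L:K]$ copies of $\calN_i^\circ/\varpi$. By Theorem~\ref{T:main}(i),
\[
\CC(u_! \calE) = \CC(u_! \calE') = \sum_i (-1)^i [\calN_i^\circ/\varpi].
\]
By Definition~\ref{D:mod p}, each term is the cycle of a coherent $\calD_X$-module whose characteristic variety has dimension at most $\dim X$. Extend scalars to $\overline{k}$ and apply Proposition~\ref{P:divisible}.
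\end{proof}

\subsection{Noncharacteristic pullback}

Our proof avoided pulling back a crystalline complex at its singular points. The formula for such pullbacks now follows from the \'etale one.

\begin{cor}[after Saito] \label{C:pullback}
Let $\calM$ be a crystalline perverse object on $X$. Let $h\colon Y \to X$ be a morphism of smooth schemes which is properly $\Car(\calM)$-transversal in the sense of \cite[Definition~7.1]{saito-cc}. Then $\CC(h^* \calM) = h^! \CC(\calM)$, where $h^!$ is the signed pullback of cycles defined there.
\end{cor}
\begin{proof}
Let $\calK$ be a perverse \'etale companion of $\calM$. By Theorem~\ref{T:main}, $\CC(\calK) = \CC(\calM)$ and $\SSupp(\calK) = \Car(\calM)$. The formula holds for $\calK$ by \cite[Theorem~7.6]{saito-cc}. Apply Theorem~\ref{T:main}(i) to the companions $h^* \calK$ and $h^* \calM$.
\end{proof}

\subsection{Sharpness and limitations}

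\begin{example} \label{E:sharp}
Take $d = p$ if $p$ is odd, and $d = 6$ if $p = 2$. Let $\calK$ be the extension by zero to $\AAA^2_k$ of the Artin--Schreier sheaf of the function $y/x^d$. Its ramification along $x = 0$ is nondegenerate, with characteristic form $\pm dy/x^d$. By \cite[Theorem~7.14]{saito-cc},
\[
\CC(\calK) = [T^*_{\AAA^2} \AAA^2] + d\,[C],
\]
where $C$ consists of the covectors $\eta\, dy$ along $x = 0$. The symplectic form restricts on $C$ to $d\eta \wedge dy$, which has rank $2$. By Theorem~\ref{T:main}, the corresponding Dwork isocrystal has the same non-Lagrangian cycle.

Characteristic cycles commute with external products \cite{saito-product}. So in the $\rho$-fold external power of $\calK$, the component $C^\rho$ has multiplicity $d^\rho$, and the symplectic form has rank $2\rho$ on it. Since $p^{\rho+1}$ does not divide $d^\rho$, the exponent in Theorem~\ref{T:involutive} is optimal.
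\end{example}

\begin{remark} \label{R:normal}
Let $V$ be a closed subscheme of $X$, possibly singular, and let $\calE$ be a lisse $\overline{\QQ}_\ell$-sheaf on $V$. Our results give a crystalline complex supported on $V$ with the same Frobenius traces and the same characteristic cycle as $\calE$. We have not shown that this complex can be taken to be an overconvergent $F$-isocrystal on $V$, even when $V$ is normal. To our knowledge this case of Deligne's conjecture is still open, as is its \'etale counterpart; see \cite{daddezio} for the obstruction.
\end{remark}

\begin{thebibliography}{99}

\bibitem{abe}
T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \textit{J. Amer. Math. Soc.} \textbf{31} (2018), 921--1057.

\bibitem{abe-caro}
T. Abe and D. Caro, Theory of weights in $p$-adic cohomology, \textit{Amer. J. Math.} \textbf{140} (2018), 879--975.

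\bibitem{abe-esnault}
T. Abe and H. Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019), 1243--1264.

\bibitem{abe-marmora}
T. Abe and A. Marmora, Product formula for $p$-adic epsilon factors, \textit{J. Inst. Math. Jussieu} \textbf{14} (2015), 275--377.

\bibitem{beilinson}
A. Beilinson, Constructible sheaves are holonomic, \textit{Selecta Math.} \textbf{22} (2016), 1797--1819.

\bibitem{berthelot-trento}
P. Berthelot, Cohomologie rigide et th\'eorie des $\calD$-modules, in \textit{$p$-adic Analysis (Trento, 1989)}, Lecture Notes in Math. 1454, Springer, 1990, 80--124.

\bibitem{berthelot2}
P. Berthelot, $\calD$-modules arithm\'etiques II: Descente par Frobenius, \textit{M\'em. Soc. Math. France} \textbf{81} (2000).

\bibitem{berthelot-intro}
P. Berthelot, Introduction \`a la th\'eorie arithm\'etique des $\calD$-modules, \textit{Ast\'erisque} \textbf{279} (2002), 1--80.

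\bibitem{bmr}
R. Bezrukavnikov, I. Mirkovi\'c, and D. Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, \textit{Ann. of Math.} \textbf{167} (2008), 945--991.

\bibitem{bitoun}
T. Bitoun, On the $p$-supports of a holonomic $\calD$-module, \textit{Invent. Math.} \textbf{215} (2019), 779--818.

\bibitem{caro-overholonomic}
D. Caro, $\calD$-modules arithm\'etiques surholonomes, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{42} (2009), 141--192.

\bibitem{caro-lagrangian}
D. Caro, Lagrangianity for log extendable overconvergent $F$-isocrystals, \textit{Math. Z.} \textbf{287} (2017), 325--339.

\bibitem{daddezio}
M. D'Addezio, Some remarks on the companions conjecture for normal varieties, arXiv:2006.09954 (2020).

\bibitem{deligne-constants}
P. Deligne, Les constantes des \'equations fonctionnelles des fonctions $L$, in \textit{Modular Functions of One Variable II}, Lecture Notes in Math. 349, Springer, 1973, 501--597.

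\bibitem{weil2}
P. Deligne, La conjecture de Weil, II, \textit{Publ. Math. IH\'ES} \textbf{52} (1980), 137--252.

\bibitem{drinfeld}
V. Drinfeld, On a conjecture of Deligne, \textit{Moscow Math. J.} \textbf{12} (2012), 515--542.

\bibitem{fujiwara}
K. Fujiwara, Independence of $\ell$ for intersection cohomology (after Gabber), in \textit{Algebraic Geometry 2000, Azumino}, Adv. Stud. Pure Math. 36, 2002, 145--151.

\bibitem{fulton}
W. Fulton, \textit{Intersection Theory}, second edition, Springer, 1998.

\bibitem{gille-szamuely}
P. Gille and T. Szamuely, \textit{Central Simple Algebras and Galois Cohomology}, Cambridge Univ. Press, 2006.

\bibitem{kedlaya1}
K.S. Kedlaya, \'Etale and crystalline companions, I, \textit{\'Epijournal G\'eom. Alg.} \textbf{6} (2022), article no. 20; section numbers as cited in \cite{kedlaya2}.

\bibitem{kedlaya2}
K.S. Kedlaya, \'Etale and crystalline companions, II, arXiv:2008.13053, version of March 24, 2026.

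\bibitem{lafforgue}
L. Lafforgue,\ Chtoucas de Drinfeld et correspondance de Langlands, \textit{Invent. Math.} \textbf{147} (2002), 1--241.

\bibitem{laumon}
G. Laumon, Sur la cat\'egorie d\'eriv\'ee des $\calD$-modules filtr\'es, in \textit{Algebraic Geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, Springer, 1983, 151--237.

\bibitem{pan-zhang-zhang}
X. Pan, D. Zhang, and X. Zhang, Asymptotic Betti bounds for hypersurfaces in a singular variety, arXiv:2601.20179 (2026).

\bibitem{saito-cc}
T. Saito, The characteristic cycle and the singular support of a constructible sheaf, \textit{Invent. Math.} \textbf{207} (2017), 597--695.

\bibitem{saito-product}
T. Saito, Characteristic cycle of the external product of constructible sheaves, \textit{Manuscripta Math.} \textbf{154} (2017), 1--12.

\bibitem{saito-direct}
T. Saito, Characteristic cycles and the conductor of direct image, \textit{J. Amer. Math. Soc.} \textbf{34} (2021), 369--410.

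\bibitem{saito-yatagawa}
T. Saito and Y. Yatagawa, Wild ramification determines the characteristic cycle, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{50} (2017), 1065--1079.

\bibitem{serre}
J.-P. Serre, \textit{Linear Representations of Finite Groups}, Graduate Texts in Math. 42, Springer, 1977.

\bibitem{uyz}
N. Umezaki, E. Yang, and Y. Zhao, Characteristic class and the $\varepsilon$-factor of an \'etale sheaf, \textit{Trans. Amer. Math. Soc.} \textbf{373} (2020), 6887--6927.

\bibitem{zheng}
W. Zheng, Companions on Artin stacks, \textit{Math. Z.} \textbf{292} (2019), 57--81.

\end{thebibliography}
\end{document}
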